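\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{eg}[subsection]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\OO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
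\DeclareMathOperator{\Lie}{Lie}
\setlist[enumerate]{label={\upshape(\roman*)}}

\title{The unramified Grothendieck--Serre conjecture for smooth group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the unramified Grothendieck--Serre theorem from reductive groups to twisted forms of arbitrary smooth groups, and from Dedekind bases to arbitrary base rings. Over a semilocal ind-smooth algebra, a torsor under such a group is determined by its restriction to the semilocalization at the generic points of the fibres. In particular, for every smooth algebraic group over a field, generically isomorphic torsors over a smooth variety are Zariski semilocally isomorphic. For groups of this generality, the statement fails over ramified regular local rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

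The following conjecture goes back to Serre \cite{Ser58} and Grothendieck \cite{Gro58}, \cite{Gro68}.

\begin{conj}[Grothendieck--Serre]\label{conj:gs}
If $R$ is a regular local ring and $G$ is a reductive $R$-group scheme, then the map $H^1(R,G)\to H^1(\Frac R,G)$ has trivial kernel.
\end{conj}

Liu \cite[Theorem~1.2]{Liu26} proved that this map is injective whenever $R$ is Noetherian, semilocal, and ind-smooth over a Dedekind ring $\OO$. This covers all unramified regular local rings. We show that, once the case $\dim R\le1$ is set apart, neither the reductivity of $G$ nor the hypothesis on $\OO$ is needed.

By a \emph{smooth group} we mean a smooth, separated, finitely presented group algebraic space. It need not be affine, and its fibres need not be connected. Let $\OO$ be any ring, and let $R$ be a semilocal $\OO$-algebra that is \emph{ind-smooth}, that is, a filtered colimit of smooth $\OO$-algebras. If $\fm\subset R$ is a maximal ideal lying over $\fp\subset\OO$, then $R_\fm/\fp R_\fm$ is a domain, so $\fp R_\fm$ contracts to a prime $\fq_\fm\subset R$. We put
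\[
 R_\eta=\bigl(R\setminus\textstyle\bigcup_\fm\fq_\fm\bigr)^{-1}R.
\]
For Noetherian $R$, this ring is $\Frac R$ if $\OO$ is a field, and it is a semilocal Dedekind ring if $\OO$ is Dedekind.

We call a smooth $R$-group $G$ \emph{isotrivial over $\OO$} if its two pullbacks to the Henselization of $R\otimes_\OO R$ along the diagonal are isomorphic. This holds for the base change of any smooth $\OO$-group $G_0$, and for the twist of $G_0$ by a torsor over $R$ under any smooth $\OO$-group acting on $G_0$. If $R$ is regular, it holds for every reductive $R$-group (see Lemma~\ref{lem:isotrivial}).

\begin{theorem}\label{thm:main}
Let $\OO$ be a ring, let $R$ be a semilocal ind-smooth $\OO$-algebra, and let $G$ be a smooth $R$-group that is isotrivial over $\OO$. Then
\[
 H^1(R,G)\hookrightarrow H^1(R_\eta,G).
\]
\end{theorem}

There is no restriction on the residue fields. The two classical choices of $\OO$ give the following.

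\begin{corollary}\label{cor:field}
Let $k$ be a field, let $R$ be a geometrically regular, Noetherian semilocal $k$-algebra, and let $G$ be a smooth $k$-group of finite type or, more generally, a smooth $R$-group that is isotrivial over $k$. Then $H^1(R,G)\hookrightarrow H^1(\Frac R,G)$.
\end{corollary}

For $G$ defined over $k$, Bouthier--\v{C}esnavi\v{c}ius--Scavia \cite{BCS25} showed that this map has trivial kernel. Injectivity does not follow from their theorem by twisting, since the twists of $G$ are no longer defined over $k$.

\begin{corollary}\label{cor:dedekind}
Let $R$ be a Noetherian semilocal ring that is flat and geometrically regular over a Dedekind ring $\OO$, and let $G$ be a smooth $R$-group that is isotrivial over $\OO$. The map $H^1(R,G)\to H^1(\Frac R,G)$ is injective whenever the corresponding map for the semilocal Dedekind ring $R_\eta$ is injective. In particular, it is injective if $G$ is reductive.
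\end{corollary}

The last assertion is Liu's theorem. The hypotheses of Theorem~\ref{thm:main} are tested in \S\ref{sec:examples}: the theorem fails if $G$ is flat but not smooth, if $G$ is not isotrivial, or if $R_\eta$ is replaced by $\Frac R$. It also fails for ramified regular local rings, already for a smooth affine model of $\Gm$ over $\mathbb Z_{(p)}$. That group is not reductive, and we prove nothing about the ramified case of Conjecture~\ref{conj:gs}.

We deduce Theorem~\ref{thm:main} from a specialization theorem of Lang--Nishimura type.

\begin{theorem}\label{thm:specialization}
Let $A$ be a semilocal ring, let $G$ be a smooth $A$-group, and let $X$ be a smooth affine $A$-scheme with a section $s$. Let $E$ and $P$ be $G$-torsors over $A$ and $X$, respectively. Suppose that $P\simeq E$ over an open of $X$ that meets each irreducible component of a closed fibre of $X$ through which $s$ passes. Then $s^*P\simeq E$.
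\end{theorem}

This theorem has further consequences. The first one concerns groups that degenerate along a stratification.

\begin{theorem}\label{thm:stack}
Let $\mathcal X$ be an algebraic stack with affine diagonal, let $G$ be a smooth group over $\mathcal X$, and let $X\to\mathcal X$ be a smooth morphism from an affine scheme. Let $R$ be a semilocal ring of $X$. For each maximal ideal $\fm\subset R$, let $\xi_\fm\in\Spec R$ be the image of the generic point of the component of $\Spec k_\fm\times_{\mathcal X}X$ that contains the tautological point. Two $G$-torsors over $R$ are isomorphic if they are isomorphic over the semilocalization of $R$ at the $\xi_\fm$.
\end{theorem}

For example, a strict normal crossings divisor on a smooth $k$-variety $X$ defines a smooth map $X\to[\A^n_k/\Gm^n]$, and $\xi_\fm$ is then the generic point of the stratum through $\fm$. Already for $n=1$, the theorem applies to the dilatation of any smooth $k$-group along a smooth subgroup over the divisor. Such dilatations include parahoric and congruence subgroups.

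The second consequence extends the product formula \cite[Theorem~1.5]{Liu26}. For a field $A$, the third is due to Florence--Gille \cite{FG21}.

\begin{theorem}\label{thm:product}
In the setting of Theorem~\ref{thm:main}, suppose that $R$ is Noetherian and $G$ is affine. Let $r\in R$ be invertible in $R_\eta$, and let $\widehat R$ be the $r$-adic completion of $R$. Then $G(\widehat R[\frac1r])=G(\widehat R)\,G(R[\frac1r])$.
\end{theorem}

\begin{theorem}\label{thm:laurent}
For every semilocal ring $A$ and every smooth affine $A$-group $G$, the map $H^1(A,G)\to H^1(A(\!(t)\!),G)$ is injective.
\end{theorem}

\subsection{History}
We recall the results closest to ours. A fuller account is in \cite{Ces22}.
\begin{enumerate}
\item Conjecture~\ref{conj:gs} is due to Colliot-Th\'el\`ene--Sansuc \cite{CTS87} for tori, and to Nisnevich \cite{Nis84} and Guo \cite{Guo22} for semilocal Dedekind rings. For rings containing a field it is due to Fedorov--Panin \cite{FP15} and Panin \cite{Pan20}.
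\item For unramified rings of mixed characteristic, quasi-split groups were treated by \v{C}esnavi\v{c}ius \cite{Ces22a}, constant reductive groups by Guo--Liu \cite{GL23}, totally isotropic groups by \v{C}esnavi\v{c}ius--Fedorov \cite{CF23}, and all reductive groups by Liu \cite{Liu26}.
\item For ramified rings, Guo \cite{Guo26} treated quasi-split groups in dimension two, and Tursunbaev \cite{Tur26} treated the groups $\mathrm{SO}(q)$ when $2$ is invertible.
\item Nonreductive groups defined over a field $k$ were studied by Colliot-Th\'el\`ene--Ojanguren \cite{CTO92} for infinite perfect $k$. The case of arbitrary $k$ was settled in \cite{BCS25} by means of the structure theory of pseudo-reductive and quasi-reductive groups. Our proof does not use that theory.
\end{enumerate}

\subsection{Outline of the proof}
In Theorem~\ref{thm:specialization} one may take $X$ to be a curve, so that $P$ is a modification of $E$ along an $A$-quasi-finite divisor $Z$. The usual strategy is to move this modification to $\Pj^1_A$. Two obstacles arise: $Z$ need not be finite over $A$, and the known results that compare the restrictions of a torsor over $\Pj^1_A$ to two sections depend on the structure of $G$. We first treat modifications that are trivial on the closed fibres, for which the second obstacle disappears.
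\begin{itemize}
\item[(1)] If $Z$ is finite, a Horrocks-type lemma suffices (\S\ref{sec:curves}).
\item[(2)] If $Z$ is only quasi-finite, we move $P$ to an open of $\A^1_A$ and compare it with its translate by a parameter $u$. This gives a modification over a surface that is trivial along the line $u=0$ (\S\ref{sec:translation}). After a dilation in $u$, it extends across the missing points of this line, and its support then contains an $A$-finite Cartier divisor. A contraction argument produces a new curve that meets the support in an $A$-finite scheme, and (1) applies (\S\ref{sec:surface}).
\item[(3)] For an arbitrary $P$, the comparison with the translate is trivial on the closed fibres when it is regarded as a modification over the semilocal ring of $A[u]$ along $u=0$. By (2), the torsor is therefore constant on a Zariski neighbourhood of the section. If the residue fields are infinite, we evaluate at a general point. Finite residue fields are handled by removing the poles of the trivialization on the corresponding fibres (\S\ref{sec:finite}).
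\end{itemize}
The ideas of adding a dimension and of extending a torsor by dilation are taken from \cite{Liu26}, and the second goes back to Quillen \cite{Qui76}. The re-embedding of quasi-finite subschemes is taken from \cite{CF23}.

\subsection{Notation and conventions}
Rings are commutative and torsors are right torsors. A torsor under a smooth group is a smooth separated algebraic space. We often use the same letter for a torsor and its base changes. For a semilocal ring $A$, we write $J$ for its Jacobson radical and $k_\fm$ for its residue fields, and we put $X_0=X\otimes_AA/J$ for an $A$-scheme $X$. An open of $X$ that contains the closed points of an $A$-finite subscheme contains that subscheme. An \emph{$A$-curve} is a smooth affine $A$-scheme of pure relative dimension one. The Henselization of $A[t]$ along $(t)$ is denoted by $A\{t\}$, and $A\{t\}_\eta$ is its semilocalization at the primes $\fm A\{t\}$.

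\section{Preliminary results}\label{sec:prelim}

We begin with three known statements. For the first, see \cite[\S2.1]{BC22} or \cite[\S6.1]{Ces22}.

\begin{lemma}\label{lem:hensel}
If $(B,I)$ is a Henselian pair and $Y$ is a smooth separated algebraic space over $B$, then $Y(B)\to Y(B/I)$ is surjective.
\end{lemma}

\begin{lemma}[{\cite[Proposition~3.1]{Liu26}, after \cite{AHHLR24}}]\label{lem:milnor}
Let $B_1\to B_0\leftarrow B_2$ be ring maps, one of which is surjective, and let $\mathcal Y$ be an algebraic stack with quasi-separated diagonal. Then
\[
 \mathcal Y(B_1\times_{B_0}B_2)\xrightarrow{\sim}\mathcal Y(B_1)\times_{\mathcal Y(B_0)}\mathcal Y(B_2).
\]
In particular, this applies to a smooth group and to its classifying stack.
\end{lemma}

\begin{lemma}[{\cite[Lemma~2.7]{CF23}, see also \cite[Lemma~6.2]{Liu26}}]\label{lem:embed}
Let $A$ be a semilocal ring, let $C$ be an $A$-curve, and let $Z\subset C$ be an $A$-quasi-finite closed subscheme such that each $Z_{k_\fm}$ admits a closed immersion into $\A^1_{k_\fm}$. There are affine opens $C'\subset C$ and $W\subset\A^1_A$ with $Z_0\subset C'$, an \'etale map $\pi\colon C'\to W$, and a closed subscheme $Z_W\subset W$ such that $Z\cap C'=\pi^{-1}(Z_W)\xrightarrow{\sim}Z_W$.
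\end{lemma}

In this situation $C'$ and $W\setminus Z_W$ form a Nisnevich square over $W$. Torsors and their isomorphisms glue along such squares, and along their base changes \cite[Theorem~A]{Ryd11}.

The next lemma is standard for reductive groups; compare \cite[Proposition~3.1]{CF23}.

\begin{lemma}\label{lem:horrocks}
Let $G$ be a smooth group over a semilocal ring $A$, and let $E$ and $P$ be $G$-torsors over $A$ and $\Pj^1_A$. Suppose that an isomorphism $\beta\colon E\simeq P|_\infty$ is given whose reduction modulo $J$ extends to $\Pj^1_{A/J}$. Then $P\simeq E$ over $\Pj^1_A$.
\end{lemma}

\begin{proof}
Let $M$ be the functor that sends an $A$-algebra $B$ to the set of isomorphisms $E\simeq P$ over $\Pj^1_B$ that extend $\beta$. By \cite[Tag~0D1C]{SP}, applied to $\Isom(E,P)$, it is an algebraic space locally of finite presentation over $A$. The lifts of a point of $M$ across a square-zero ideal $I\subset B$ are governed by the groups
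\[
 H^i\bigl(\Pj^1_{B/I},\ \Lie(\Aut E)\otimes_AI\otimes\OO(-1)\bigr),\qquad i=0,1.
\]
These vanish, so $M$ is \'etale over $A$. Over an algebraically closed field, every morphism from $\Pj^1$ to an algebraic group is constant, so each geometric fibre of $M$ has at most one point. Thus $M$ is an open of $\Spec A$. It contains the closed points, so it is all of $\Spec A$.
\end{proof}

\section{Modifications of torsors over relative curves}\label{sec:curves}

In \S\S\ref{sec:curves}--\ref{sec:finite}, the ring $A$ is Noetherian and semilocal, $G$ is a smooth $A$-group, and $E$ is a $G$-torsor over $A$.

\begin{defn}
Let $X$ be a smooth affine $A$-scheme, and let $f$ be a function on $X$ that is nonzero at the generic points of $X_0$. A \emph{modification of $E$ along $f$} is a $G$-torsor $P$ over $X$ together with an isomorphism $\iota\colon P\simeq E$ over $X[\frac1f]$. For an ideal $\fa\subset A$, we say that $\iota$ \emph{extends modulo $\fa$} if its reduction modulo $\fa$ extends to an isomorphism over $X_{A/\fa}$. The modification is \emph{residually trivial} if $\iota$ extends modulo $J$.
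\end{defn}

Near a section, a modification over a curve may be moved to the affine line.

\begin{lemma}\label{lem:line}
Let $C$ be an $A$-curve with a section $s$, and let $(P,\iota)$ be a modification of $E$ along a function $f$ that vanishes on $s$. After shrinking $C$ around $s$, there are an affine open $W\subset\A^1_A$ containing the sections $0$ and $1$, an \'etale map $\pi\colon C\to W$ with $\pi\circ s=0$, and a modification $(Q,\iota_W)$ of $E$ along a function $f_W$ on $W$, such that
\begin{enumerate}
\item $\pi^*(Q,\iota_W)\simeq(P,\iota)$, and $\pi^*f_W$ is a unit multiple of $f$;
\item $f_W(0)=0$ and $f_W(1)\in A^\times$;
\item if $\iota$ extends modulo an ideal $\fa\subset A$, then so does $\iota_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=V(f)$. The quasi-finite locus is open, so we may shrink $C$ until $Z$ is $A$-quasi-finite and $Z_0$ is supported on $s$. Then $Z$ is a relative effective Cartier divisor. Consider the subscheme $Z\sqcup\{0\}$ of the curve $C\sqcup\A^1_A$. Its closed fibres have the form $\Spec k_\fm[t]/(t^n(t-1))$, so Lemma~\ref{lem:embed} applies to it. The two sections map to disjoint sections of $W$, which become $0$ and $1$ after an affine change of coordinate.

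The image $Z_W$ of $Z$ avoids the section $1$, and it is an effective Cartier divisor by flat descent. We shrink $W$ around $0$ and $1$ so that $Z_W=V(f_W)$, and shrink $C$ accordingly. Gluing $P$ to $E_{W\setminus Z_W}$ by means of $\iota$ gives $(Q,\iota_W)$. Gluing isomorphisms along the same square modulo $\fa$ gives (iii).
\end{proof}

\begin{proposition}\label{prop:finite}
Let $C$ be an $A$-curve with a section $s$, and let $(P,\iota)$ be a residually trivial modification of $E$ along $f$. If $Z=V(f)$ is $A$-finite and contains $s$, then $s^*P\simeq E$.
\end{proposition}

\begin{proof}
We first arrange that each $Z_{k_\fm}$ embeds into $\A^1_{k_\fm}$. If $k_\fm$ is infinite, this is automatic: the generators of the algebra of $Z_{k_\fm}$ form an open of an affine space, and this open is nonempty because $Z_{k_\fm}$ lies on a smooth curve.

For finite $k_\fm$ we use Panin's trick, as in \cite[Lemma~6.1]{Ces22a}. By the Chinese remainder theorem, there is a monic polynomial $\varphi(y)$ of any large degree $n$ over $C$ with the following properties. It is separable at all closed points of $Z$. Along $s$ it has the form $y\varphi_1(y)$, with $\varphi_1$ irreducible over the finite $k_\fm$. It is irreducible at the remaining closed points of $Z$ with finite residue field. Near $Z$, it defines a finite \'etale cover of $C$ to which $s$ lifts, and we replace $C$ by this cover. For finite $k_\fm$, the scheme $Z_{k_\fm}$ now has one rational point, and its other points have degree $\ge n-1$ and are bounded in number independently of $n$. Since $k_\fm$ is perfect, $Z_{k_\fm}$ embeds into $\A^1_{k_\fm}$ for large $n$.

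Apply Lemma~\ref{lem:embed}. The image $Z_W$ of $Z$ is $A$-finite, so it is closed in $\Pj^1_A$ and avoids $\infty$. Glue $P$ to the torsor $E$ over $\Pj^1_A\setminus Z_W$. By residual triviality, the result satisfies the hypothesis of Lemma~\ref{lem:horrocks}. It is therefore isomorphic to $E$, and so is its restriction $s^*P$.
\end{proof}

\section{Completing a modification over a surface}\label{sec:surface}

This section provides the finiteness that Proposition~\ref{prop:finite} requires. The first lemma uses the classical contraction of a relative curve by a horizontal divisor; compare \cite[\S6.7]{BLR90}.

\begin{lemma}\label{lem:skolem}
Let $\Omega$ be a smooth affine $A$-scheme of pure relative dimension two, let $\Sigma\subset\Omega$ be a closed subscheme whose closed fibres have dimension $\le1$, and let $\sigma\in\Sigma(A)$. Let $D\subset\Sigma$ be an effective Cartier divisor that is finite over $A$. Suppose that, for each $\fm$, the scheme $(\Sigma_{k_\fm})_{\mathrm{red}}$ is smooth of dimension one at $\sigma(\fm)$, and that its component through $\sigma(\fm)$ meets $D$. Then there is a locally closed $A$-curve $\Gamma\subset\Omega$ that contains $\sigma$ and for which $\Gamma\cap\Sigma$ is $A$-finite.
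\end{lemma}

\begin{proof}
Embed $\Sigma$ as an open of a projective $A$-scheme $\overline\Sigma$. Being $A$-finite, $D$ is closed in $\overline\Sigma$, so it is an effective Cartier divisor there. Since $D$ is affine, the maps
\[
 H^1\bigl(\overline\Sigma,\OO((n-1)D)\bigr)\to H^1\bigl(\overline\Sigma,\OO(nD)\bigr)
\]
are surjective. These are Noetherian modules, so the maps are bijective for large $n$. For such $n$, every section of $\OO(nD)|_D$ lifts to $\overline\Sigma$. As $D$ is semilocal, we may lift a generator. Together with the canonical section of $\OO(nD)$, the lift defines a morphism $\psi\colon\overline\Sigma\to\Pj^1_A$ such that $\psi^{-1}(0)=D$ as sets.

Let $\overline\Sigma\to\Sigma^c\to\Pj^1_A$ be the Stein factorization, and let $S\subset\Sigma$ be the open set of points of $\Sigma$ at which $\psi$ is quasi-finite. By Zariski's main theorem \cite[4.4.1]{EGAIII}, the map $S\to\Sigma^c$ is an open immersion. We have $D\subset S$. We also have $\sigma\subset S$, because the component of $\Sigma_{k_\fm}$ through $\sigma(\fm)$ meets $D$ without lying in it, so that $\psi$ is nonconstant on it. Each one-dimensional component of $\Sigma^c_{k_\fm}$ surjects onto $\Pj^1_{k_\fm}$, so it meets $D$. Hence $\Sigma^c_{k_\fm}\setminus S$ is finite.

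Embed $\Sigma^c$ into a projective space over $A$. For every large $d$ and every $k=k_\fm$, there is a hypersurface of degree $d$ over $k$ that
\begin{itemize}
\item passes through $\sigma(\fm)$;
\item avoids $\Sigma^c_k\setminus S$ and the finitely many points at which $(S_{\bar k})_{\mathrm{red}}$ is not a smooth curve;
\item meets $(S_{\bar k})_{\mathrm{red}}$ transversally.
\end{itemize}
For infinite $k$, these conditions hold on a dense open of the linear system of hypersurfaces through $\sigma(\fm)$, by Bertini's theorem over $\bar k$. For finite $k$, we use Poonen's Bertini theorem with prescribed values on a finite subscheme \cite[Theorem~1.2]{Poo04}. Lift these hypersurfaces to a hypersurface $H$ over $A$ that contains $\sigma$.

The proper $A$-scheme $T=H\cap\Sigma^c$ lies in $S$, because its closed fibres do. It is thus closed in the affine scheme $\Omega$, so it is finite over $A$. As $T$ is semilocal, it is cut out on $\Sigma$ by a single function $g$ on an affine neighbourhood of $T$ in $\Omega$. By transversality, $V(g)$ is smooth of relative dimension one at the closed points of $T$. We take for $\Gamma$ a small affine neighbourhood of $T$ in $V(g)$.
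\end{proof}

We now create the divisor $D$ by a dilation, in a variant of \cite[Lemma~3.3]{Liu26}.

\begin{proposition}\label{prop:plane}
Let $V=\Spec A[w,u][\frac1h]$ contain the sections $\sigma_0=(0,0)$ and $\sigma_1=(0,1)$. Let $(P,\iota)$ be a modification of $E$ over $V$ along a polynomial $f\in A[w,u]$. Suppose that
\begin{enumerate}
\item $(P,\iota)$ is residually trivial, and $\iota|_{u=0}$ extends to an isomorphism $\theta$ over $V\cap\{u=0\}$;
\item $f(w,0)$ is nonzero modulo every maximal ideal of $A$;
\item $f(0,u)=0$, and in each closed fibre the zero set of $f$ agrees with the line $w=0$ near $\sigma_1$.
\end{enumerate}
Then $\sigma_1^*P\simeq E$.
\end{proposition}

\begin{proof}
\emph{Step 1: compactifying the line $u=0$.} Write $w=w_1/w_0$, and let $f^*,h^*$ be the homogenizations of $f,h$ with respect to $w$ alone. The binary form $w_0\cdot(h^*f^*)|_{u=0}$ is nonzero modulo every maximal ideal. It therefore defines an $A$-finite relative effective Cartier divisor $D\subset\Pj^1_A$, which contains the section $w=0$. Choose an affine open $U=\Spec B\subset\Pj^1_A$ that contains $D$ and on which $\OO(1)$ is trivial, and regard forms as elements of $B$. Put $q=w_0\cdot h^*|_{u=0}$. It is a unit along $w=0$.

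We replace $V$ by $V\cap(U[\frac1q]\times\A^1)$, the function $f$ by $f^*$, and $h$ by $h^*/(h^*|_{u=0})$. Then $V$ still contains $\sigma_0$ and $\sigma_1$, and
\[
 V=\Spec B_q[u][\tfrac1h],\qquad h\in1+uB_q[u],\qquad f\in B[u],\qquad D=V(q\cdot f|_{u=0})\subset U.
\]

\emph{Step 2: dilation.} Put $v_N=u/q^N$. For large $N$ we have $h\in1+v_NB[v_N]$, and we set $B_N=B[v_N][\frac1h]$. Then $B_N[\frac1q]=B_q[u][\frac1h]$ and $B_N/(v_N)=B$. A polynomial in $B_q[u]$ whose constant term is in $B$ lies in $B[v_N]$ for large $N$. Therefore
\[
 B_\infty:=\varinjlim_NB_N\simeq B_q[u][\tfrac1h]\times_{B_q}B,
\]
where the map to $B_q$ is evaluation at $u=0$. As $q$ is also a nonzerodivisor in $B/JB$, the same description holds modulo $J$.

By Lemma~\ref{lem:milnor}, the isomorphism $\theta$ glues $P$ and $E_B$ to a torsor over $B_\infty$. The extension of $\iota$ to $V_0$ agrees with $\theta$ on $V_0\cap\{u=0\}$, because the two agree on a dense open of this reduced scheme by (ii). By Lemma~\ref{lem:milnor} again, it extends to an isomorphism over $B_\infty/JB_\infty$. Both the torsor and this isomorphism descend to some $B_N$. We have thus extended $P$ to a residually trivial modification of $E$ along $qf$ over the smooth surface $\Omega=\Spec B_N$.

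\emph{Step 3: restriction to a curve.} Put $\Sigma=V(qf)\subset\Omega$. Then $\Sigma\cap\{v_N=0\}=D$. Since $q\cdot f|_{u=0}$ is a nonzerodivisor in $B$, the function $v_N$ is a nonzerodivisor on $\Sigma$. So $D$ is an $A$-finite effective Cartier divisor on $\Sigma$. By (iii), the section $\sigma_1$ lies in $\Sigma$, and the only component of $\Sigma_{k_\fm}$ through it is the line $w=0$. This line meets $D$ at $\sigma_0$. Lemma~\ref{lem:skolem} gives an $A$-curve $\Gamma\subset\Omega$ through $\sigma_1$ such that $\Gamma\cap\Sigma$ is $A$-finite. Proposition~\ref{prop:finite}, applied to the restriction of the modification to $\Gamma$, gives $\sigma_1^*P\simeq E$.
\end{proof}

\section{Comparing a torsor with its translates}\label{sec:translation}

The following construction will be used twice.

\begin{lemma}\label{lem:translate}
Let $W\subset\A^1_A$ be an affine open containing the section $0$. Let $(Q,\iota)$ be a modification of $E$ along a function $f$ on $W$ with $f(0)=0$, and put $F=Q|_0$. Let $\Lambda$ be the semilocal ring of $W$ at the closed points of finitely many sections, and let $u\in\Lambda$ be the coordinate. There are a $\Lambda$-curve $C$ with a section $s$, and a modification $(P,\iota')$ of $F_\Lambda$ along a function $g$ on $C$ that vanishes on $s$, such that
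\begin{enumerate}
\item $s^*P\simeq Q|_{\Spec\Lambda}$;
\item $\iota'$ extends modulo $u\Lambda$;
\item if $\iota$ extends modulo an ideal $\fa\subset A$, then $\iota'$ extends modulo $\fa\Lambda$;
\item if $\mathfrak n\subset\Lambda$ is a maximal ideal over $\fm\subset A$ with $f\notin\mathfrak n$, then the zero set of $g$ in $C_{\Lambda/\fm\Lambda}$ agrees with $s$ near $s(\mathfrak n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hensel}, there are an affine \'etale neighbourhood $\pi\colon(X,s)\to(W,0)$ and an isomorphism $\theta\colon\pi^*Q\simeq F_X$. Let $C\subset X_\Lambda$ be the preimage of $W$ under $\pi+u\colon X_\Lambda\to\A^1_A$. It contains the section $s$. Put
\[
 P=(\pi+u)^*Q,\qquad g=f(\pi)f(\pi+u),\qquad
 \iota'=\theta\circ(\pi^*\iota)^{-1}\circ(\pi+u)^*\iota.
\]
The maps $\pi$ and $\pi+u$ are \'etale on the closed $\Lambda$-fibres, so $g$ has finitely many zeros there. Assertions (i) and (iii) are immediate. Modulo $u$ we have $\iota'=\theta$, which gives (ii). In (iv), the factor $f(\pi+u)$ is a unit at $s(\mathfrak n)$, and $s(\fm)$ is an isolated zero of $f(\pi)$ on $X_{k_\fm}$.
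\end{proof}

We can now remove the finiteness hypothesis from Proposition~\ref{prop:finite}.

\begin{proposition}\label{prop:residual}
Let $C$ be an $A$-curve with a section $s$, and let $(P,\iota)$ be a residually trivial modification of $E$ along a function that vanishes on $s$. Then $s^*P\simeq E$.
\end{proposition}

\begin{proof}
Put $F=s^*P$. Lemma~\ref{lem:line} gives a residually trivial modification $Q$ of $E$ along a function $f_W$ on an open $W\subset\A^1_A$, with $Q|_0\simeq F$. Since $f_W(1)$ is a unit, $Q|_1\simeq E$.

Let $\Lambda$ be the semilocal ring of $W$ along the sections $0$ and $1$. Apply Lemma~\ref{lem:translate}, and then apply Lemma~\ref{lem:line} over the base $\Lambda$. We obtain a modification $(P',\iota')$ of $F$ along a function $f$, over a neighbourhood of the section $w=0$ in $\Spec\Lambda[w]$. We have $P'|_{w=0}\simeq Q|_{\Spec\Lambda}$, and $\iota'$ extends both modulo $u\Lambda$ and modulo $J\Lambda$.

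The semilocal ring of $\Spec\Lambda[w]$ along $w=0$ is the semilocal ring of $\Spec A[w,u]$ along $\sigma_0\cup\sigma_1$. Hence these data spread out to a principal open $V\subset\Spec A[w,u]$ containing $\sigma_0$ and $\sigma_1$, and we may take $f\in A[w,u]$. We check the hypotheses of Proposition~\ref{prop:plane}, with $F$ in place of $E$. Condition (i) has just been noted. Condition (ii) holds because $f$ is nonzero on the closed $\Lambda$-fibres. Condition (iii) holds because $f$ vanishes on $w=0$, and by Lemma~\ref{lem:translate}~(iv) and Lemma~\ref{lem:line}~(i). We conclude that $F\simeq\sigma_1^*P'\simeq Q|_1\simeq E$.
\end{proof}

\section{Removing poles over finite residue fields}\label{sec:finite}

Let $k$ be a finite field, and put $O=k\{t\}$ and $L=O[\frac1t]$. For a smooth $k$-group $H$, write $H(O)_1=\ker(H(O)\to H(k))$. Each nonzero $\rho\in tO$ defines an endomorphism $t\mapsto\rho$ of $L$, whose effect on points we write as $x\mapsto x(\rho)$. For an $H$-torsor $F$ over $k$, we call a subset $\mathcal S\subset F(L)$ \emph{stable} if it is nonempty and closed under
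\begin{itemize}
\item the substitutions $x\mapsto x(\rho)$;
\item the operation $(x,y,z)\mapsto xy^{-1}z$;
\item the right action of $H(O)_1$ and the left action of $(\Aut F)(O)_1$.
\end{itemize}

\begin{lemma}\label{lem:stable}
Every stable subset $\mathcal S\subset F(L)$ meets $F(k)$.
\end{lemma}

\begin{proof}
We first treat three cases in which $F=H$.

If $H$ is an abelian variety, then $H(L)=H(O)=H(k)H(O)_1$, and the claim is clear.

If $H$ is connected reductive, the Cartan decomposition \cite[3.3.3]{Tit79} writes any $x\in\mathcal S$ as $a\lambda(t)b$, with $a,b\in H(k[\![t]\!])$ and a $k$-cocharacter $\lambda$. Replacing $a$ by a close approximation in $H(O)$, we may assume that $a,b\in H(O)$. Multiplying on both sides by elements of $H(O)_1$, we may assume that $a,b\in H(k)$. Then $\mathcal S$ contains $x\cdot x(t^2)^{-1}\cdot x=ab$.

If $H=\Ga$, then $\mathcal S$ contains $\varphi(t^{-1})$ for some polynomial $\varphi$ over $k$. For a positive integer $n>\deg\varphi$, the $n$-fold differences of $\varphi$ vanish, so
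\[
 \sum_{\varnothing\ne I\subset\{1,\dots,n\}}(-1)^{|I|-1}\,\varphi\Bigl(\sum_{i\in I}t^{-i}\Bigr)=\varphi(0).
\]
Each value of $\varphi$ on the left arises from $\varphi(t^{-1})$ by a substitution, and the signs add up to $1$. Hence $\varphi(0)\in\mathcal S$.

In general, $k$ is algebraically closed in $L$, so a point of $\mathcal S$ lies on a component of $F$ that is an $H^0$-torsor. By Lang's theorem, $\mathcal S$ meets $c_0H^0(L)$ for some $c_0\in F(k)$. Since $k$ is perfect, there is a chain $H^0=H_0\supset\dots\supset H_m=1$ of smooth connected subgroups, each normal in the preceding one, whose successive quotients are of the three types above.

Suppose that $\mathcal S$ meets $c_iH_i(L)$ with $c_i\in F(k)$. Then $\{x\in H_i(L):c_ix\in\mathcal S\}$ is stable. So is its image in $(H_i/H_{i+1})(L)$, because $H_i(O)_1\to(H_i/H_{i+1})(O)_1$ is surjective by smoothness. This image therefore contains a $k$-point, which lifts to some $a\in H_i(k)$ by Lang's theorem. Thus $\mathcal S$ meets $c_iaH_{i+1}(L)$. The lemma follows by induction.
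\end{proof}

\begin{proposition}\label{prop:poles}
Let $F$ be a $G$-torsor over $A$ with $F(A\{t\}_\eta)\ne\varnothing$. There is an $e\in F(A\{t\}_\eta)$ whose reduction modulo $\fm$ lies in $F(k_\fm\{t\})$ for every maximal ideal $\fm$ with finite residue field.
\end{proposition}

\begin{proof}
It suffices to correct a given $e$ at one such $\fm$ without changing its reductions at the other maximal ideals. Put $k=k_\fm$. Let $\mathcal S\subset F(L)$ be the set of reductions modulo $\fm$ of those points of $F(A\{t\}_\eta)$ that agree with $e$ modulo every other maximal ideal of $A$. By Lemma~\ref{lem:stable}, it is enough to show that $\mathcal S$ is stable.

It is clearly closed under $(x,y,z)\mapsto xy^{-1}z$. A nonzero $\rho\in tO$ lifts to an element of $tA\{t\}$ that is congruent to $t$ modulo the other maximal ideals. Substituting this lift for $t$ defines an $A$-endomorphism of $A\{t\}$. It is injective on each closed fibre, so it extends to $A\{t\}_\eta$. Thus $\mathcal S$ is closed under substitutions.

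Finally, let $a\in G(O)_1$. By Lemma~\ref{lem:milnor}, it glues with the identity over $A$ and over the other closed fibres to a point of $G$ with values in
\[
 A\times_{A/J}(A/J)\{t\}=A\{t\}/tJA\{t\}.
\]
This point lifts to $G(A\{t\})$ by Lemma~\ref{lem:hensel}. The same argument applies to the smooth group $\Aut F$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:specialization}}
\emph{Reduction to a curve.} Replacing $G$ by $\Aut E$ and $P$ by $\Isom(E,P)$, we may assume that $E$ is trivial. We must show that $F=s^*P$ is trivial. After shrinking $X$ around $s$, its closed fibres are irreducible and $P$ is trivial over $X[\frac1f]$, where $f$ is nonzero on each closed fibre. The ring $A$ is the filtered union of the semilocalizations of its finitely generated subrings at the contractions of its maximal ideals. By a limit argument we may thus assume that $A$ is Noetherian, and then that it is connected.

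Shrinking $X$ again, we find an \'etale map $X\to\A^n_A$ that sends $s$ to the origin. The case $n=0$ is clear. Otherwise, the image of $V(f)_{k_\fm}$ lies in a hypersurface of $\A^n_{k_\fm}$. For large $N$, the curve $t\mapsto(t,t^N,\dots,t^{N^{n-1}})$ lies in none of these hypersurfaces. It lifts to a map $\Spec A\{t\}\to X$ that extends $s$, and $f$ becomes a unit in $A\{t\}_\eta$. By Lemma~\ref{lem:hensel}, the pullback of $P$ to $A\{t\}$ is isomorphic to $F$. Hence $F(A\{t\}_\eta)\neq\varnothing$.

Choose $e$ as in Proposition~\ref{prop:poles} and spread it out. It makes $F_C$ a modification of the trivial torsor, where $C$ is an affine \'etale neighbourhood of the zero section of $\A^1_A$. We may assume that the defining function vanishes on the section and has no other zeros on $C_0$. The trivialization then extends modulo each $\fm$ with finite residue field. By Lemma~\ref{lem:line}, we obtain a modification $(Q,\iota)$ of the trivial torsor along a function $f_W$ on an open $W\subset\A^1_A$, such that $Q|_0\simeq F$, $f_W(0)=0$, $f_W(1)\in A^\times$, and $\iota$ extends modulo each $\fm$ with finite residue field.

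\emph{Moving the section.} Choose $b\in A$ that is congruent to $0$ modulo $\fm$ if $k_\fm$ is infinite, and to $1$ if $k_\fm$ is finite. It is a section of $W$. Let $\Lambda$ be the semilocal ring of $W$ along $b$, and form the modification of $F_\Lambda$ given by Lemma~\ref{lem:translate}. It is residually trivial over $\Lambda$: we use part (ii) of that lemma at the infinite residue fields, and part (iii) at the finite ones. Proposition~\ref{prop:residual}, applied over $\Lambda$, gives $Q|_{\Spec\Lambda}\simeq F_\Lambda$. Thus $Q\simeq F$ over an open $W'\subset W$ containing $b$.

Each closed fibre of $W'[\frac1{f_W}]$ has a rational point. Indeed, it is a nonempty open of the affine line, and it contains $1$ if the field is finite. These points lift to a section $b'$ of $W'[\frac1{f_W}]$. Hence $F\simeq Q|_{b'}$ is trivial.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $E,E'$ be $G$-torsors over $R$ that are isomorphic over $R_\eta$. They are then isomorphic over $R[\frac1r]$ for some $r\notin\bigcup_\fm\fq_\fm$. Let $B$ be the Henselization of $R\otimes_\OO R$ along the diagonal, with its maps $p_1,p_2\colon R\to B$ and $s\colon B\to R$. We regard $B$ as an ind-smooth $R$-algebra through $p_1$.

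Choose an isomorphism $p_2^*G\simeq p_1^*G$. After composing it with an automorphism of $G$, we may assume that it is the identity along $s$. Then $p_2^*E$ and $P=p_2^*E'$ are $p_1^*G$-torsors, and their restrictions along $s$ are $E$ and $E'$. Lemma~\ref{lem:hensel} gives $p_2^*E\simeq p_1^*E$. Hence $P\simeq p_1^*E$ over $B[1/p_2(r)]$.

Let $\fm\subset R$ be a maximal ideal lying over $\fp\subset\OO$. Through $p_2$, the local ring of $B\otimes_Rk_\fm$ at $s$ is faithfully flat over $R_\fm/\fp R_\fm$. So $p_2(r)$ is nonzero in this local ring. Now descend $P$, the element $p_2(r)$, and the isomorphism to a smooth $R$-algebra $B'$ that maps to $B$. The scheme $X=\Spec B'$ inherits the section $s$. The descended element is nonzero in the local ring of $X_{k_\fm}$ at $s$, hence at the generic point of the component through $s$. Theorem~\ref{thm:specialization} gives $E'\simeq s^*P\simeq E$.\qed

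\begin{lemma}\label{lem:isotrivial}
Let $R$ be an $\OO$-algebra, and let a smooth $\OO$-group $H$ act on a smooth $\OO$-group $G_0$ by automorphisms. The twist of $G_0$ by an $H$-torsor $T$ over $R$ is isotrivial over $\OO$. If $R$ is regular, then every reductive $R$-group is isotrivial over $\OO$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hensel}, the two pullbacks of $T$ to the Henselization are isomorphic. This gives the first claim. For the second, we may assume that $R$ is connected. A reductive $R$-group is the twist of a split group $G_0$ by a torsor under $\Aut(G_0)=G_0^{\mathrm{ad}}\rtimes\mathrm{Out}(G_0)$ \cite[Expos\'e~XXIV, \S1]{SGA3}. As $R$ is normal, the connected components of the induced $\mathrm{Out}(G_0)$-torsor are finite over $R$ \cite[Expos\'e~X, \S5]{SGA3}. Hence the torsor reduces to $H=G_0^{\mathrm{ad}}\rtimes\Gamma$ for a finite subgroup $\Gamma\subset\mathrm{Out}(G_0)$.
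\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:field} and~\ref{cor:dedekind}]
In both cases $R$ is ind-smooth by Popescu's theorem \cite[Tag~07GC]{SP}, so Theorem~\ref{thm:main} applies. For reductive $G$, we use Lemma~\ref{lem:isotrivial} and Guo's theorem \cite{Guo22} that $H^1(R_\eta,G)\to H^1(\Frac R_\eta,G)$ is injective for a semilocal Dedekind ring $R_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
After shrinking $X$, the two torsors $E,E'$ are defined over $X$ and are isomorphic over an open $U$ that contains the $\xi_\fm$. The scheme $Y=\Spec R\times_{\mathcal X}X$ is smooth and affine over $R$, and it has a tautological section $s$. Over $Y$ there is a canonical isomorphism $p_1^*G\simeq p_2^*G$, which is the identity along $s$. By Lemma~\ref{lem:hensel}, we have $p_2^*E\simeq p_1^*E$ after replacing $Y$ by an affine \'etale neighbourhood of $s$. Theorem~\ref{thm:specialization}, applied to $p_2^*E'$ and the open $p_2^{-1}(U)$, gives $E'\simeq E$ over $R$.
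\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
By formal gluing \cite[Lemma~2.2.11]{BC22}, an element $g\in G(\widehat R[\frac1r])$ glues the trivial torsors over $\widehat R$ and $R[\frac1r]$ to a torsor over $R$. This torsor is trivial over $R_\eta$, hence over $R$ by Theorem~\ref{thm:main}. A trivialization gives the required factorization of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laurent}]
Let $E,E'$ be $G$-torsors over $A$ that are isomorphic over $A(\!(t)\!)$. For a smooth affine scheme, the $A\{t\}[\frac1t]$-points are dense in the $A(\!(t)\!)$-points \cite[Proposition~5.4.21]{GR03}. Applying this to $\Isom(E,E')$, we find that $E\simeq E'$ over $X[\frac1t]$ for an affine \'etale neighbourhood $X$ of the zero section of $\A^1_A$. Now apply Theorem~\ref{thm:specialization} to $P=E'_X$.
\end{proof}

\section{Sharpness of the hypotheses}\label{sec:examples}

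\begin{eg}[Ramified rings]
Let $p$ be an odd prime, put $\OO=\mathbb Z_{(p)}$, and let
\[
 G=\Spec\OO[x^{\pm1},y]/(x^2-1-py).
\]
This is a smooth affine model of $\Gm$, namely its dilatation along $\mu_2$ in the closed fibre. Let $R$ be the localization of $\OO[a,b]/(b^2-a^2(1+a)-p)$ at $(p,a,b)$. It is a ramified regular local ring of dimension two, and $R/p$ is the local ring of an irreducible curve at a node. Multiplication in the variable $x$ makes
\[
 E=\Spec R[x^{\pm1},y]/(x^2-(1+a)-py)
\]
a $G$-torsor. Over $R_{(p)}$ it has the point $(x,y)=(b/a,1/a^2)$. It has no $R$-point, because the square roots $\pm b/a$ of $1+a$ in $\Frac(R/p)$ do not lie in $R/p$. So Theorem~\ref{thm:main} does not extend to regular local rings that are merely flat over $\OO$.
\end{eg}

\begin{eg}[Nonsmooth groups]
We use an action considered by Gabber--Gille--Moret-Bailly \cite{GGMB14}. Over $\mathbb F_p$, let $\Ga\rtimes\Gm$ act on $\A^1$ by $(x,\lambda)\cdot c=x^p+\lambda^pc$. The stabilizer of $0$ is $G=\alpha_p\rtimes\Gm$. Each point $c$ of $\A^1$ gives a $G$-torsor $E_c$, and $E_c\simeq E_{c'}$ over a ring $S$ if and only if $c'=x^p+\lambda^pc$ for some $x\in S$ and $\lambda\in S^\times$. Take $R=\mathbb F_p(a)[t]_{(t)}$. The torsors $E_a$ and $E_{t^pa}$ are isomorphic over $\Frac R$. They are not isomorphic at $t=0$, because $a$ is not a $p$-th power in $\mathbb F_p(a)$.
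\end{eg}

\begin{eg}[Isotriviality and the ring $R_\eta$]
Let $R$ be the semilocal ring of $\A^1_k$ at two closed points $\fm_1,\fm_2$. Consider the following opens of the constant group $\mathbb Z/2$ over $R$:
\[
 G=(\mathbb Z/2)_R\setminus\{(1,\fm_1),(1,\fm_2)\},\qquad
 E=(\mathbb Z/2)_R\setminus\{(1,\fm_1),(0,\fm_2)\}.
\]
Then $G$ is a smooth group, and $E$ is a generically trivial $G$-torsor without an $R$-point. With $\OO=k$, this shows that Theorem~\ref{thm:main} fails without isotriviality. With $\OO=R$, it shows that $R_\eta$ cannot be replaced by $\Frac R$.
\end{eg}

\end{document}
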